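# Teichmüller rays with no limit in Thurston's boundary have Hausdorff codimension 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Masur proved that almost every Teichmüller ray converges in Thurston's compactification, and Lenzhen showed that some do not. We prove that, from every point of every Teichmüller space of complex dimension at least two, the non-convergent rays have Hausdorff codimension exactly 1/2. The same codimension holds for the non-uniquely ergodic foliations in Thurston's sphere. We also show that the Masur–Smillie constant is 1/2 in every component of every stratum of Abelian or quadratic differentials of rank at least two.

## 1. Introduction

Let $S$ have genus $g$ and $n$ punctures, and put $d=3g-3+n$. The Teichmüller rays from a base point are parametrized by the sphere $S^{2d-1}$ of unit quadratic differentials. How large is the set of rays that fail to converge to a point of $\mathcal{PMF}(S)$?

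### Previous results

Masur [M82] proved that this set has measure zero. Lenzhen [Le] found the first non-convergent ray, and further explicit families appear in [LLR, CMW, BLMR, LMR]. To my knowledge, its dimension was not known for any $S$ with $d\ge2$.

A non-convergent ray without vertical saddle connections has a non-uniquely ergodic vertical foliation. The converse is false [CMW], so lower bounds for non-unique ergodicity do not answer the question.

For non-unique ergodicity itself, Masur [M92] proved that on every flat surface the non-uniquely ergodic directions have dimension at most $1/2$. Masur and Smillie [MS] proved that, outside low-complexity cases, the dimension is almost everywhere a positive constant on each stratum component. This constant was known to equal $1/2$ in:

- $\mathcal H(2)$, by Athreya and Chaika [AC];
- the hyperelliptic Abelian components, by Chaika and Masur [CM];
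- one non-hyperelliptic component of $\mathcal H(g-1,g-1)$ for each $g\ge3$, by Wei [We].

There are also sharp results for special loci in genus two [Ch, WY]. Through the hyperelliptic involution, $\mathcal H(2)$ accounts for non-unique ergodicity when $d=2$. None of these sharp results covers a principal stratum with $d\ge3$.

### New results

Call a measured foliation *oscillating* if it is arational (minimal and filling), its transverse measure is not ergodic, and no Teichmüller ray with this vertical foliation converges in Thurston's compactification.

**Theorem A.** *Let $d\geq2$.*

1. *For every base point, the non-convergent rays have Hausdorff dimension $2d-\frac32$ in every nonempty open subset of $S^{2d-1}$.*
2. *The oscillating foliations, and the minimal non-uniquely ergodic foliations, have dimension $2d-\frac32$ in every nonempty open subset of $\mathcal{PMF}(S)$.*

We identify Abelian differentials with their squares and regard surfaces as punctured at their poles. The *rank* of a stratum is $g$ for squares. Otherwise it is $g-1+o/2$, where $o$ is the number of singularities of odd order.

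**Theorem B.** *Let $\mathcal Q$ be a component of a stratum of rank at least two. For almost every $X\in\mathcal Q$, the oscillating directions on $X$ have dimension $1/2$ in every interval. The same holds for the non-ergodic and for the non-uniquely ergodic directions.*

This includes every Abelian component of genus at least two. The rank hypothesis is necessary: Katok's isotropy argument [Ka] bounds the number of ergodic measures of a minimal foliation without saddle connections by the rank.

The new content of both theorems is the lower bound. The upper bounds follow from [M92] and slicing, as in [AC].

### Method

Chaika and Masur split an interval exchange into two blocks that take turns. A block is renormalized freely until it reaches a prescribed position, which fails with exponentially small probability. It then undergoes a long restricted phase, which costs half a dimension. The resulting set is measured on typical slices.

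We apply this idea to two disjoint flat cylinders that nearly fill the surface. The free phase (Proposition 3) enlarges one cylinder. The restricted phase (Lemma 2) replaces one cylinder by a distant one in the complement of the other.

Two features make this work. First, the restricted phase preserves a natural measure, and the free phase is needed only rarely. Second, the cylinders become thin alternately, which forces hyperbolic length ratios to oscillate, as in the examples of [Le, LLR].

Summable area exchange comes from [MS], the tree of directions follows [Ch], and our bands are versions of Veech's rigidity towers [Ve]. Averaging the discarded mass over initial surfaces also appears in [CM, We].

### Results used

Let $G=\mathrm{PSL}_2(\mathbb R)$, and let $\mu$ be the Masur–Veech probability measure on the area-one part of a stratum component. Results on Abelian differentials are applied to orientation double covers when necessary.

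* **(F1)** The Teichmüller flow is ergodic for $\mu$. The representation of $G$ on $L^2_0(\mu)$ has no almost invariant vectors, with marked points allowed [AG]. The number of cylinders of circumference at most $2$ is $\mu$-integrable [EM].
* **(F2)** On every surface, the non-uniquely ergodic directions have dimension at most $1/2$ [M92].
* **(F3)** If a ray has arational vertical foliation $F$, each of its limit points is a projective transverse measure on $F$ [M82; CMW, §3]. Two rays with vertical foliation $F$ stay a bounded distance apart [Iv].
* **(F4)** A component of rank $r$ contains a horizontally periodic surface whose core curves span an $r$-dimensional subspace of the cotangent space [Wr, §8].
* **(F5)** Let $E\subset\mathbb R^D$ and $\sigma>0$. If $\mathcal H^{D-1+\sigma}(E)=0$, almost every line meets $E$ in an $\mathcal H^\sigma$-null set. If $E$ is Borel and $\dim E>D-1+\sigma$, then in almost every direction some line meets $E$ in dimension greater than $\sigma$ [Mat, Chapters 7 and 10].

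Positive constants $c,C$ depend only on the stratum and may change from line to line.

## 2. Pairs of cylinders

Fix $\mathcal Q$ as in Theorem B. When counting cylinders we pass to a finite cover of $\mathcal Q$ that is a manifold. Cylinders are open and maximal unless stated otherwise, and $|A|$ denotes area.

Suppose non-parallel cylinders $A,A'$ have core curves $\gamma,\gamma'$ with holonomies $v,v'$, defined up to sign. They meet in $i(\gamma,\gamma')$ congruent parallelograms, so
$$|A\cap A'|=i(\gamma,\gamma')\,\frac{|A|\,|A'|}{|v\times v'|}.\tag{1}$$

A *pair* is a triple $p=(X,A,A')$, where $X\in\mathcal Q$ has area one and $A,A'$ are disjoint non-parallel cylinders. We call $A'$ a *partner* of $A$. Put
$$\bar p=(X,A',A),\qquad \kappa(p)=|v\times v'|,\qquad e(p)=1-|A|-|A'|.$$
Use $G$ to make $v,v'$ perpendicular and of equal length. The *size* of $p$ is the reciprocal of the length of the shortest saddle connection in this frame. Thus $\kappa(p)\ge\operatorname{size}(p)^{-2}$.

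Counting pairs on $X$ and integrating against $\mu$ gives a $G$-invariant measure on pairs. The group acts freely, and the frames above give a section. Hence this measure is Haar measure times a measure $m$ on the quotient. From now on, sets of pairs are $G$-invariant and maps are $G$-equivariant. By the definition of $m$,
$$\Psi_*m\le Nm\quad\text{if $\Psi$ is at most $N$-to-one and does not change $X$.}\tag{2}$$

Call $X$ *generic* if parallel saddle connections remain parallel under all small deformations in the stratum. This condition is $G$-invariant and has full measure.

Make $A$ horizontal and $A'$ vertical. A *horizontal component* is a component of the complement of the singular points and horizontal saddle connections. Each is a cylinder or a minimal component. Vertical components are defined similarly.

**Lemma 1.** *If $X$ is generic, then $A'$ lies in a minimal horizontal component $W(p)$, and $A$ lies in a minimal vertical component $W(\bar p)$. These two components cover $X$ up to a null set.*

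*Proof.* Shearing one horizontal component horizontally, and leaving the rest unchanged, is a deformation in the stratum. It tilts every vertical saddle connection that meets this component. The same holds with the directions exchanged.

Shearing $A'$ leaves $A$ horizontal. By genericity, no horizontal saddle connection meets $A'$. So $A'$ lies in one horizontal component $W(p)$, which cannot be a horizontal cylinder. The same argument gives $W(\bar p)$.

Shearing a horizontal component $V\ne W(p)$ leaves $A'$ vertical, so $V$ meets no vertical saddle connection. Likewise, no vertical component other than $W(\bar p)$ meets a horizontal saddle connection.

It follows that $V$ lies in a single vertical component. That component contains all but finitely many points of the horizontal saddle connections bounding $V$. It must therefore be $W(\bar p)$. ∎

Put $\delta(p)=|W(p)\setminus A'|$.

### The restricted phase

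Fix $(X,A)$ and normalize $v=(1,0)$. For a partner $A'$ with holonomy $(x,y)$, put $s(A')=x/y$. This is defined up to an additive constant common to all partners.

Call a pair *large* if $|A|,|A'|>1/3$ and $\kappa\le1/2$. If $(X,A,A')$ and $(X,A,A'')$ are distinct large pairs, then $A'$ and $A''$ overlap and so are not parallel. By (1),
$$|v'\times v''|\ge\tfrac13,\qquad |s(A')-s(A'')|=\frac{|v'\times v''|}{|v\times v'|\,|v\times v''|}\ge1.\tag{3}$$

Let $\mathcal E$ be a measurable set of large pairs. For $p=(X,A,A')\in\mathcal E$, let $\Phi_{\mathcal E}(p)=(X,A,A'')$ be the next pair of $\mathcal E$ in the order of increasing $s$. Put $\operatorname{gap}(p)=s(A'')-s(A')$, or $\infty$ if there is no next pair.

**Lemma 2.** *The map $\Phi_{\mathcal E}$ is defined almost everywhere on $\mathcal E$. It satisfies $(\Phi_{\mathcal E})_*m\le m$ and $\int_{\mathcal E}\operatorname{gap}\,dm\le C$, with $C$ independent of $\mathcal E$.*

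*Proof.* Represent $p$ with $v=(1,0)$ and $s(A')=0$. Consider the pairs
$$R_\theta\begin{pmatrix}a&0\\0&1/a\end{pmatrix}\begin{pmatrix}1&-s\\0&1\end{pmatrix}p,$$
where $p\in\mathcal E$, $R_\theta$ is a rotation, $1\le a\le2$ and $0\le s<\operatorname{gap}(p)$. Haar measure is $a\,da\,d\theta\,ds$. So this set has measure equal to a constant times $\int\operatorname{gap}\,dm$.

Forgetting $A'$ is injective on this set. Indeed, the holonomy of $A$ determines $\theta$ and $a$. After undoing these two matrices, $A'$ is the last partner in $\mathcal E$ with nonpositive $s$-value. Since $A$ has circumference at most $2$, (F1) bounds the integral.

In particular, the gap is finite almost everywhere. The map $\Phi_{\mathcal E}$ is injective, so (2) applies. ∎

### The free phase

**Proposition 3.** *There is $C_0$ with the following property. Let $0<\varepsilon\le1/2$, $B\ge2$ and $T=B^{\varepsilon^{-C_0}}$. Outside a set of $m$-measure at most $1/B$, every generic pair $p=(X,A,A')$ with $\kappa\le1$ and size at most $B$ admits a pair $p''=(X,A,A'')$ such that*
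$$W(p'')=W(p),\qquad \delta(p'')\le\varepsilon,\qquad\kappa(p'')\le\varepsilon,$$
$$\operatorname{size}(p'')\le T,\qquad |s(A'')-s(A')|\le T.$$

Each surface has countably many cylinders, so $A''$ can be chosen measurably. The next two sections prove the proposition.

## 3. Bands

We first record a hitting estimate, proved by the usual argument for walks on expanders. Let $K_h,K_v$ be the cones of vectors within $20^\circ$ of the horizontal and vertical axes.

**Lemma 4.** *Let $\mathcal N$ be a stratum component, possibly with marked points. Let $O\subset\mathcal N$ be measurable and $n\ge1$. For all $Y\in\mathcal N$ outside a set of measure at most $\exp(-c\mu(O)n)$, there is $M\in G$ with*
$$MY\in O,\quad Me_1\in K_h,\quad Me_2\in K_v,\quad 2^n\le|Me_2|\le25^n,\quad |Me_1|\le C2^{-n}.$$

*Proof.* Let $\nu$ be normalized Haar measure on a small compact neighborhood of $\operatorname{diag}(1/4,4)$. Its elements map $K_v$ into itself and expand vectors there by factors in $[2,5]$. Their inverses map $K_h$ into itself.

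By (F1), the operator $Pf(Y)=\int f(bY)\,d\nu(b)$ has norm $\rho<1$ on $L^2_0$ [BHV, Appendix G.4]. If $f$ vanishes on $O$, then $|\int f|^2\le(1-\mu(O))\|f\|^2$. Hence
$$\|Pf\|^2\le\bigl(1-(1-\rho^2)\mu(O)\bigr)\|f\|^2.$$
The stationary $\nu$-walk therefore avoids $O$ at times $n,\dots,2n$ with probability at most $\exp(-c\mu(O)n)$. By Fubini, the same bound holds for some fixed sequence $b_1,\dots,b_{2n}$ and a $\mu$-random starting point.

Put $H_k=b_k\cdots b_1$. Let $\beta$ be the unipotent matrix fixing $e_2$ for which $\beta e_1$ is parallel to $H_{2n}^{-1}e_1\in K_h$. Since $\beta$ preserves $\mu$, outside a set of the stated measure we have $H_k\beta Y\in O$ for some $k\in[n,2n]$.

Take $M=H_k\beta$. Then $Me_2=H_ke_2$, and $Me_1$ is parallel to $(b_{2n}\cdots b_{k+1})^{-1}e_1\in K_h$. The last inequality follows from $\det M=1$. ∎

A *diagram* consists of two nonempty lists, left and right, in which each label occurs exactly twice in total. Its parameter space $\Omega$ consists of the points $\omega=(\lambda,\tau)$, where $\tau\in[0,1)$ and the numbers $\lambda_i>0$ sum to $1$ along each list.

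Given $\omega$, divide the two sides of the circle $\gamma=\mathbb R/\mathbb Z$ into intervals of these lengths. Start at $0$ on the left and at $\tau$ on the right. Join the two intervals labelled $i$ by a foliated strip, using a translation if they are on opposite sides and a flip otherwise. Call the leaves of the open strips *passages*. A leaf arriving at $\gamma$ continues on the other side.

An *$\varepsilon$-band with shift $h$*, where $0<|h|\le\varepsilon$, consists of an open interval $J\subset\gamma$, a side, and an integer $N\geq1$ with these properties:

1. The first $N$ passages of the leaves leaving $J$ on that side exist and are all distinct.
2. The leaf from $z\in J$ then arrives at $z+h$ from the other side.
3. The passages of those leaves that start more than $|h|$ from the ends of $J$ make up a proportion at least $1-\varepsilon$ of every strip.

**Lemma 5.** *For each diagram there is $C$ such that, for $\varepsilon\le1/2$ and $T\ge2$,*
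$$\operatorname{Leb}\{\omega:\text{ there is no $\varepsilon$-band with }|h|\ge1/T\}\le C\,T^{-\varepsilon^C}.$$

*Proof.* **Model surfaces.** Let $\xi=(\xi_i)$ sum to zero along each list, with $\sum|\xi_i|<1/10$. In $\mathbb R\times\mathbb R/\mathbb Z$, draw two closed polygonal curves with edge vectors $(\xi_i,\lambda_i)$ in the orders of the two lists. Start them at $(-w,0)$ and $(w,\tau)$, where $w$ is chosen so that the annulus between them has area one. This annulus contains $\{|x|<0.3\}$.

Glue equally labelled edges by translations or half-turns, and mark all vertices. The resulting surfaces $Y(\omega,\xi)$ lie in one stratum component $\mathcal N$. With $\gamma=\{x=0\}$, their horizontal leaves realize the passages of $\omega$. The passages of strip $i$ are those crossing the edge $E_i$ labelled $i$.

Let $a$ range over a small neighborhood of the identity in the upper triangular group. The edge vectors and one crossing vector, subject to the relation that the two boundary sums agree, are period coordinates on $\mathcal N$. Thus
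$$(\omega,\xi,a)\mapsto aY(\omega,\xi)$$
pulls $\mu$ back to a measure comparable to Lebesgue measure.

This map has bounded multiplicity. By (1), a surface has at most one cylinder of area at least $0.6$ with holonomy near $(0,1)$. This cylinder determines $a$. The horizontal leaves leaving it determine the vertices, up to finitely many labellings.

**The target.** Put $u=c\sqrt\varepsilon$ with $c$ small. Let $O$ consist of the surfaces
$$R_{\pi/4}\operatorname{diag}(1/u,u)\,aY(\omega,\xi),$$
where $\omega$ lies in a fixed compact subset of $\Omega$ of positive measure and $|\xi|,\|a-I\|\le cu^2$. Then $\mu(O)\ge\varepsilon^C$.

Every $Z\in O$ is glued from an annulus whose edges are within $5^\circ$ of a diagonal direction. Apart from points within $O(u)$ of its boundary, this annulus is a flat cylinder of circumference $\asymp u$ and height $\asymp1/u$.

Consider a straight line within $25^\circ$ of either axis that enters the annulus. It crosses to the other boundary. The crossing has length $\asymp1/u$, of which only $O(u)$ lies within distance $O(u)$ of the boundary.

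**Hitting the target gives a band.** Let $n$ be large, and suppose that all $\lambda_i\ge2^{-n}$. Suppose also that $Z=MaY(\omega,\xi)\in O$, with $M$ as in Lemma 4. The images of horizontal leaves have direction in $K_h$. Since $|Me_1|/|Me_2|\le C4^{-n}$, the images of $\gamma$ and of every $E_i$ are within $25^\circ$ of the vertical.

Take a segment of the image of $\gamma$ that crosses the cylinder of $Z$. Leaves starting on this segment, except within $O(u)$ of its ends, go once around the cylinder and return to it. They are shifted by a constant $\asymp u$. Let $J$ be the interval of these starting points. The return arcs are disjoint, so properties 1 and 2 hold.

The arcs in property 3 cover all points at distance at least $Cu$ from the boundary of the annulus. The image of $E_i$ joins marked points, so it is a concatenation of complete crossings of the annulus. These arcs therefore cover all but a proportion $O(u^2)\le\varepsilon$ of it. This is property 3.

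In the original coordinate on $\gamma$, we have $|h|\le Cu^2|J|\le\varepsilon$ and $|h|\ge cu\,25^{-n}$.

**Conclusion.** The lemma is trivial for $T\le C\varepsilon^{-2}$. Otherwise take $n=\lfloor(\log T)/10\rfloor$, so that $cu\,25^{-n}\ge1/T$. If $\omega$ has no suitable band, then either some $\lambda_i<2^{-n}$, or $aY(\omega,\xi)$ is exceptional in Lemma 4 for all $\xi$ and $a$. Such $\omega$ have measure at most $C2^{-n}+C\exp(-c\varepsilon^Cn)$. ∎

## 4. Proof of Proposition 3

Normalize $v=(\kappa,0)$ and $v'=(0,1)$, and let $\gamma$ be the central closed geodesic of $A'$. First return of horizontal leaves to $\gamma$ divides $W(p)$ into rectangles of heights $\lambda_i$ and widths $w_i\le1/\lambda_i$.

The division points on $\gamma$ are those whose leaf hits a singular point before returning. Their number is bounded by the number of horizontal prongs. After labelling, we obtain one of finitely many diagrams and a parameter $\omega(p)\in\Omega$.

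**Lemma 6.** *Consider the generic pairs with $\kappa\le1$ and size at most $B$. After removing a set of measure at most $1/(2B)$, we have*
$$m\{p:\omega(p)\in E\}\le B^C\operatorname{Leb}(E)$$
*for each diagram and each measurable $E\subset\Omega$.*

*Proof.* Here *polynomial* means bounded by $B^C$.

**Charts.** In the present frame, all saddle connections have length at least $B^{-2}$. Every point is then within $CB^2$ of a singular point [MS]. So the Delaunay triangles are polynomially bi-Lipschitz to a unit equilateral triangle.

There are finitely many combinatorial types of triangulation. For each, the edge vectors range in a fixed rational linear subspace. The holonomy of a path of length at most $R\ge1$ between singular points is an integer linear form in the edge vectors, with coefficients at most $B^CR$.

In particular, there are polynomially many choices of the forms giving $v$ and $v'$. For each choice, the conditions that $v$ is horizontal and $v'=(0,1)$ define an affine subspace, which we call a *sheet*. We impose no area condition on a sheet. Our pairs lie in balls of polynomial radius in the sheets.

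In linear coordinates beginning with $v,v'$, the map from $G\times\text{sheet}$ to period coordinates has Jacobian a constant times $\kappa$. Also, horizontal rescaling by a factor in $[1/2,1]$ varies the area without changing vertical periods. Hence a condition on vertical periods has $m$-measure at most $B^C$ times its total Lebesgue measure in these balls.

The sheets have integer equations with polynomial coefficients. Cramer's rule gives two facts.

* **(a)** On a sheet, the vertical part of an integer form either is a rational constant with polynomial denominator, or has gradient of norm at least $B^{-C}$.
* **(b)** Suppose the vertical parts of $k$ integer forms with polynomial coefficients map a sheet onto $\mathbb R^k$. Then the preimage of $E\subset\mathbb R^k$ in our ball has measure at most $B^C\operatorname{Leb}(E)$.

For each integer form, with largest coefficient $H\ge1$ in absolute value, discard the set where its vertical part is nonzero and has absolute value less than $(BH)^{-C_1}$. By (a), for large $C_1$ the total discarded measure is at most $1/(2B)$. On the remaining pairs:

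> (∗) A path of length at most $R\geq1$ between singular points has vertical period either zero or at least $(BR)^{-C}$ in absolute value.

**The widths are polynomial.** Suppose each side of $\gamma$ has an interval of length at least $l$. This holds initially for a constant $l>0$. If some $\lambda_i<l$, let $l'$ be the largest such value.

Take a maximal run of consecutive intervals shorter than $l$. Both its endpoints adjoin rectangles of width at most $1/l$. So the leaves from these endpoints hit singular points within distance $1/l$. Together with the run, they form a path of length at most $3/l$ whose vertical period lies in $(0,Cl']$. By (∗), $l'\ge(l/B)^C$.

Now replace $l$ by $l'$ and repeat. After boundedly many steps we obtain $\lambda_i\ge B^{-C}$, and hence $w_i\le B^C$, for all $i$.

**Surjectivity.** Each $\lambda_i$, and also $\tau$, is the vertical period of a path made of two horizontal separatrix segments and an arc of $\gamma$. These paths have polynomial length, so there are polynomially many choices for their forms.

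We may stretch each rectangle vertically, keeping the total length of each side of $\gamma$ equal to one, and reglue along $\gamma$ with a new twist. This leaves all horizontal gluings and the complement of $W(p)$ unchanged. Small such deformations stay in the sheet and realize a neighborhood of $\omega(p)$ in the affine span of $\Omega$.

Choose affine coordinates on $\Omega$ from among the $\lambda_i$ and $\tau$. Apply (b) to their forms, and sum over all choices. ∎

Take $T_1=B^{\varepsilon^{-C_2}}$ with $C_2$ large. By Lemmas 5 and 6, outside a set of measure $1/B$ the parameter $\omega(p)$ has an $\varepsilon$-band with $|h|\ge1/T_1$.

In $X$, this band is a flat rectangle $[0,L]\times J$ with embedded interior. Its point $(L,z)$ is the point $z+h$ of $\gamma$. Since the area is at most one, $L\le1/|J|\le T_1$.

When $z$ and $z-h$ lie in $J$, the segment from $(0,z)$ to $(L,z-h)$ is a closed geodesic. These geodesics lie in one cylinder $A''$, with holonomy $(L,-h)$. They cover every leaf of the rectangle that starts more than $|h|$ from the ends of $J$. Property 3 gives $|W(p)\setminus A''|\le\varepsilon$.

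These geodesics avoid $A$, so $A''$ is disjoint from $A$ by (1). Lemma 1 gives $W(p'')=W(p)$. Moreover,
$$B^{-2}T_1^{-1}\le\kappa(p'')=\kappa|h|\le\varepsilon,\qquad |s(A'')-s(A')|=\frac{L}{\kappa^2|h|}\le B^4T_1^2.$$
The matrix making $(\kappa,0)$ and $(L,-h)$ perpendicular and of equal length has norm at most $(BT_1)^C$. Thus $\operatorname{size}(p'')\le(BT_1)^C$. A large $C_0$ completes the proof. ∎

## 5. The alternating construction

For $2^j\le k<2^{j+1}$, put $\varepsilon_k=4^{-j}$. Choose a power of two $k_0$ with $\sum_{k\ge k_0}\varepsilon_k<10^{-3}$. We construct random pairs $p_k=(X,A_k,A_{k+1})$ on one surface.

### Initial pairs

By (F4), some surface in $\mathcal Q$ has two disjoint cylinders whose holonomies are independent linear functions on the stratum. A small deformation makes them non-parallel. Increase their heights until they have the same very large area, and rescale.

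Taking a small neighborhood, we obtain a set of generic pairs of finite positive measure and bounded size. On this set both areas lie in $(0.49,0.51)$, and $e,\kappa\le\varepsilon_{k_0}$.

Choose $p_{k_0-1}$ from this set according to normalized $m$. Let $B_{k_0-1}\ge2$ bound both its size and the density of its law. Independently, choose independent uniform digits $i_k\in\{n_k,\dots,2n_k-1\}$ for $k\ge k_0$. The integers $n_k$ are specified below.

### Step $k$

Start with $\bar p_{k-1}=(X,A_k,A_{k-1})$.

**Free phase.** If $k=2^j$ or $k=2^j+1$, apply Proposition 3 with $\varepsilon=\varepsilon_k$ and $B=B_{k-1}/\varepsilon_k$. Stop if the pair is exceptional. Otherwise replace it by $p''$. With $T$ from that proposition, put $B_k=(2T+1)B_{k-1}$.

For all other $k$, leave the pair unchanged and put $B_k=B_{k-1}$.

**Restricted phase.** Let $\mathcal E_k$ be the set of generic large pairs with size at most $B_k$, with $\kappa\le\varepsilon_k$, and with

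- $\delta\le\varepsilon_k$ and $e\le9\varepsilon_k$, if $k$ is a power of two;
- $e\le2\varepsilon_k$, otherwise.

Apply $\Phi_{\mathcal E_k}$ exactly $i_k$ times to obtain $p_k$. Stop if the sum of the gaps exceeds $2Cn_kB_k/\varepsilon_k$, where $C$ is the constant of Lemma 2.

### The step is well defined

We check that the pair lies in $\mathcal E_k$ after the free phase.

If $k=2^j$, then $e(p_{k-1})\le8\varepsilon_k$ and $|A''|\ge|A_{k-1}|-\varepsilon_k$. So $e(p'')\le9\varepsilon_k$.

If $k=2^j+1$, then $A_k$ fills $W(p_{k-1})$ up to area $\varepsilon_k$, and $A''$ fills $W(\bar p_{k-1})$ up to area $\varepsilon_k$. Lemma 1 gives $e(p'')\le2\varepsilon_k$.

In the remaining cases, we use that $e$, $\kappa$ and size are unchanged by $p\mapsto\bar p$.

The areas of $A''$ and $A_{k+1}$ differ from $|A_{k-1}|$ by at most $9\varepsilon_k$. So all areas stay in $(0.48,0.52)$, and all the pairs are large. We also have
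$$|A_{k-1}\triangle A_{k+1}|\le e(p_{k-1})+e(p_k)\le17\varepsilon_k.\tag{4}$$

### Survival

Fix the digits. By (3), the free phase is at most $(2T+1)$-to-one. By (2) and Lemma 2, the law of the surviving pair throughout the restricted phase of step $k$ is at most $B_km$.

The free phase therefore stops with probability at most $B_{k-1}/B=\varepsilon_k$. The restricted phase stops with probability at most $\varepsilon_k$, by Lemma 2 and Markov's inequality.

The total stopping probability is less than one. By Fubini, for a positive-measure set of initial pairs, a positive-measure set of digit sequences survives forever.

The numbers $B_k$ do not depend on the $n_k$, and $B_k\ge1/\varepsilon_k$ for $k\geq k_0$. They change only twice in each dyadic block. At each change, $\log B_k\le\varepsilon_k^{-C}\log B_{k-1}$. Hence
$$\log\log B_k=O\bigl((\log k)^2\bigr).$$
Take $n_k=\lceil\exp(\Lambda e^{\sqrt k})\rceil$. Then
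$$\log B_k=o(\log n_k),\qquad \log n_{k+1}/\log n_k\to1.\tag{5}$$
Choose $\Lambda$ so large that $B_k^7/n_k$ is uniformly as small as needed below.

### The limiting directions

Fix an initial pair for which a positive-measure set of sequences survives. Use the frame in which its two holonomies are perpendicular and of equal length.

For a surviving sequence, let $v_k$ be the holonomy of $A_k$, with length $L_k$ and direction $\theta_k$. Put $\kappa_k=\kappa(p_k)$. Put $\sigma_k=s(A_{k+1})-s(A_{k-1})$, computed relative to $A_k$. Then
$$B_k^{-2}\le\kappa_k\le\varepsilon_k,\qquad n_k/2\le\sigma_k\le Cn_kB_k^2.$$
Computing in a frame where $v_k=(1,0)$ gives
$$v_{k+1}=\pm\kappa_k\sigma_kv_k\pm(\kappa_k/\kappa_{k-1})v_{k-1}.$$
By induction, the second term is at most half as long as the first. So
$$2\le\frac{n_k}{4B_k^2}\le\frac{L_{k+1}}{L_k}\le Cn_kB_k^2.\tag{6}$$
The sine of the angle between $v_k$ and $v_{k+1}$ is $\kappa_k/(L_kL_{k+1})$. Thus $\theta_k$ converges to a direction $\theta$, and
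$$|\theta-\theta_k|\le\frac{C\varepsilon_k}{L_kL_{k+1}}.\tag{7}$$
For large $\Lambda$, all these directions are within $1/10$ of $\theta_{k_0}$.

**Lemma 7.** *The limiting directions have Hausdorff dimension at least $1/2$.*

*Proof.* Put $N_k=n_{k_0}\cdots n_k$. Suppose two surviving sequences first differ at digit $k$, and mark the data of the second with a star. Then $A_{k+1}$ and $A^*_{k+1}$ are distinct partners of $A_k$. By (3),
$$|\theta_{k+1}-\theta^*_{k+1}|\ge\frac1{3L_{k+1}L^*_{k+1}}.$$
By (6), the two lengths agree up to a factor $CB_k^4$. By (6) and (7), both $|\theta-\theta_{k+1}|$ and $|\theta^*-\theta^*_{k+1}|$ are at most
$$\frac{CB_{k+1}^6}{n_{k+1}L_{k+1}L^*_{k+1}}.$$
So, by (5) and (6), for every $\eta>0$ there is $c_\eta>0$, independent of the two sequences, such that
$$|\theta-\theta^*|\ge\frac1{6L_{k+1}L^*_{k+1}}\ge c_\eta N_k^{-2-\eta}.$$

Restrict the product measure on digits to the surviving sequences, and push it forward to directions. Consider an interval of length $r$, where
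$$c_\eta N_{k+1}^{-2-\eta}\le r<c_\eta N_k^{-2-\eta}.$$
All sequences mapping into it agree through digit $k$, so its mass is at most $1/N_k$. By (5), this is at most $r^{1/(2+2\eta)}$ for small $r$. The mass distribution principle proves the lemma. ∎

## 6. The rays oscillate

**Proposition 8.** *A limiting direction containing no saddle connection is oscillating.*

*Proof.* Rotate the direction to the vertical. The vertical foliation $F$ is arational because it has no saddle connection.

Let $\gamma_k$ be the core curve of $A_k$, and let $x_k>0$ be the absolute value of the horizontal part of $v_k$. By (6) and (7),
$$x_kL_{k+1}\to0,\qquad L_k/L_{k+1}\to0.\tag{8}$$

**Non-ergodicity.** By (4), the sets $A_{2k}$ converge in measure to a set of area in $[0.48,0.52]$. A unit vertical segment starting in $A_k$ stays in $A_k$, except for starting points of total area at most $2x_k\to0$. So the limit set is invariant, and the transverse measure is not ergodic.

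**Hyperbolic lengths.** Put $t_k=\log L_{k+1}$ and $X_k=\operatorname{diag}(e^{t_k},e^{-t_k})X$. Let $\ell_k$ denote hyperbolic length on $X_k$. By (8), on $X_k$ the circumference of $A_k$ tends to $0$, and that of $A_{k+1}$ tends to $1$.

Put $\eta_j=(17\sum_{l\ge j}\varepsilon_l)^{1/2}$. We claim that, for fixed $j\geq k_0$ and $k\to\infty$,
$$\liminf_{k-j\text{ odd}}e^{-t_k}\ell_k(\gamma_j)\ge c\,x_j,\qquad
\limsup_{k-j\text{ even}}e^{-t_k}\ell_k(\gamma_j)\le C\eta_jx_j.\tag{9}$$

Suppose $k-j$ is odd. The modulus of $A_{k+1}$ on $X_k$ is bounded below, so $\ell_k(\gamma_{k+1})\le C$. By (4), $|A_j\cap A_{k+1}|\ge1/4$. The collar lemma and (1) give
$$\ell_k(\gamma_j)\ge c\,i(\gamma_j,\gamma_{k+1})\ge c\,|v_j\times v_{k+1}|.$$
Since $|v_j\times v_{k+1}|/L_{k+1}\to x_j$, the first estimate follows.

Suppose $k-j$ is even. Let $\rho_k$ be the density of the hyperbolic metric relative to the flat metric on $X_k$. Then $\int\rho_k^2=2\pi|\chi|$, where $\chi$ is the Euler characteristic.

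The height $H_k$ of $A_k$ on $X_k$ tends to infinity. A point of $A_k$ at distance at least $\sqrt{H_k}$ from its boundary is the center of an immersed flat disc of that radius. The Schwarz lemma gives $\rho_k\le2/\sqrt{H_k}$ there. The rest of $A_k$ has area at most $2/\sqrt{H_k}$. By Cauchy–Schwarz, $\int_{A_k}\rho_k\to0$.

By (4), $|A_j\setminus A_k|\le\eta_j^2$. Another application of Cauchy–Schwarz gives
$$\int_{A_j}\rho_k\le C\eta_j+o(1).$$
The closed flat geodesics of $A_j$ have flat length $(1+o(1))e^{t_k}x_j$ on $X_k$. Averaging their hyperbolic lengths, we get
$$\ell_k(\gamma_j)\le(1+o(1))\frac{e^{t_k}x_j}{|A_j|}\int_{A_j}\rho_k.$$
This proves (9).

**Non-convergence.** Applying (9) to $j$ and $j+1$ gives
$$\liminf_k\frac{\ell_k(\gamma_j)}{\ell_k(\gamma_{j+1})}\le C\eta_j\frac{x_j}{x_{j+1}},\qquad
\limsup_k\frac{\ell_k(\gamma_j)}{\ell_k(\gamma_{j+1})}\ge\frac1{C\eta_j}\frac{x_j}{x_{j+1}}.$$

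Take any ray with vertical foliation $F$. By (F3), it stays a bounded distance from ours. By Wolpert's inequality, a $K$-quasiconformal map changes hyperbolic geodesic lengths by a factor at most $K$. So the same two inequalities hold along this ray, with a larger constant independent of $j$. Since $\eta_j\to0$, for large $j$ the length ratio has no limit.

If the ray converged, its limit would be a transverse measure on $F$, by (F3). Since $F$ is arational, that measure would have positive intersection with both curves. The length ratio would then converge, a contradiction. ∎

## 7. Proofs of the theorems

**Proof of Theorem B.** Only countably many directions contain saddle connections. Affine maps carry oscillating directions to oscillating directions. Also, an open set of elements of $G$ moves all limiting directions of an initial pair to within $45^\circ$ of the vertical.

Lemma 7 and Proposition 8 therefore give a positive-measure set $\mathcal G\subset\mathcal Q$ of surfaces on which the oscillating directions within $45^\circ$ of the vertical have dimension at least $1/2$.

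By ergodicity, for almost every $X$ and every rotation $R$ through a rational angle, we have $\operatorname{diag}(e^t,e^{-t})RX\in\mathcal G$ for arbitrarily large $t$. The corresponding intervals of directions on $RX$ shrink to the vertical. This gives the lower bound in every interval. The upper bound is (F2). ∎

**Proof of Theorem A(2).** The principal stratum has $4g-4+n$ simple zeros and $n$ simple poles, so its rank is $d$.

Outside a countable union of hypersurfaces, every foliation in $\mathcal{MF}(S)$ is the vertical foliation of a principal differential without vertical saddle connections. Near such a differential, take period coordinates $(x,y)\in U\times V$, where $U,V\subset\mathbb R^{2d}$ are balls.

The vertical foliation depends only on $x$, which is a train-track coordinate on $\mathcal{MF}(S)$. The points of the line $x+sy$ that lie in $U$ are directional foliations of the surface $(x,y)$.

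By Theorem B, almost every such line meets the oscillating foliations in $U$ in dimension $1/2$. By the first part of (F5), these foliations have dimension at least $2d-\frac12$ in $U$.

By (F2), every such line meets the Borel set of non-uniquely ergodic foliations in dimension at most $1/2$. By the second part of (F5), that set has dimension at most $2d-\frac12$ in $U$.

The charts can be taken arbitrarily small, and the omitted hypersurfaces have dimension $2d-1$. The sets in question are cones, so projectivizing lowers their dimension by one. ∎

**Proof of Theorem A(1).** Fix the base Riemann surface. The map sending a quadratic differential to its vertical foliation is a homogeneous homeomorphism onto $\mathcal{MF}(S)$ [HM]. The non-principal differentials form a proper complex algebraic subset, which is negligible here.

At a principal differential $q$, the derivative of the real period map is
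$$\phi\longmapsto\operatorname{Re}\left[\frac{\phi}{2\sqrt q}\right].$$
The form $\phi/\sqrt q$ is holomorphic on the orientation cover, because $q$ has simple zeros and has a simple pole at every puncture. A holomorphic form whose periods have zero real part vanishes. So the real period map is a local diffeomorphism.

It follows that the principal differentials with a vertical saddle connection lie in countably many hypersurfaces. Near every other principal differential, the map to $\mathcal{MF}(S)$ preserves Hausdorff dimension.

Among these remaining differentials, the non-convergent ones include all those with oscillating vertical foliation. By (F3), they all have minimal non-uniquely ergodic vertical foliation. Part (2) gives dimension $2d-\frac32$ in every nonempty open subset of the unit sphere. ∎

## References

[AC] J. Athreya, J. Chaika, *The Hausdorff dimension of non-uniquely ergodic directions in H(2) is almost everywhere 1/2*, Geom. Topol. 19 (2015).

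[AG] A. Avila, S. Gouëzel, *Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichmüller flow*, Ann. of Math. 178 (2013).

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge Univ. Press, 2008.

[BLMR] J. Brock, C. Leininger, B. Modami, K. Rafi, *Limit sets of Teichmüller geodesics with minimal nonuniquely ergodic vertical foliation, II*, arXiv:1601.03368.

[Ch] Y. Cheung, *Hausdorff dimension of the set of nonergodic directions*, Ann. of Math. 158 (2003).

[CM] J. Chaika, H. Masur, *The set of non-uniquely ergodic d-IETs has Hausdorff codimension 1/2*, Invent. Math. 222 (2020).

[CMW] J. Chaika, H. Masur, M. Wolf, *Limits in PMF of Teichmüller geodesics*, J. Reine Angew. Math. 747 (2019).

[EM] A. Eskin, H. Masur, *Asymptotic formulas on flat surfaces*, Ergodic Theory Dynam. Systems 21 (2001).

[HM] J. Hubbard, H. Masur, *Quadratic differentials and foliations*, Acta Math. 142 (1979).

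[Iv] N. Ivanov, *Isometries of Teichmüller spaces from the point of view of Mostow rigidity*, Amer. Math. Soc. Transl. Ser. 2, 202 (2001).

[Ka] A. Katok, *Invariant measures of flows on oriented surfaces*, Soviet Math. Dokl. 14 (1973).

[Le] A. Lenzhen, *Teichmüller geodesics that do not have a limit in PMF*, Geom. Topol. 12 (2008).

[LLR] C. Leininger, A. Lenzhen, K. Rafi, *Limit sets of Teichmüller geodesics with minimal non-uniquely ergodic vertical foliation*, arXiv:1312.2305.

[LMR] A. Lenzhen, B. Modami, K. Rafi, *Teichmüller geodesics with d-dimensional limit sets*, arXiv:1608.07945.

[M82] H. Masur, *Two boundaries of Teichmüller space*, Duke Math. J. 49 (1982).

[M92] H. Masur, *Hausdorff dimension of the set of nonergodic foliations of a quadratic differential*, Duke Math. J. 66 (1992).

[MS] H. Masur, J. Smillie, *Hausdorff dimension of sets of nonergodic measured foliations*, Ann. of Math. 134 (1991).

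[Mat] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge Univ. Press, 1995.

[Ve] W. Veech, *The metric theory of interval exchange transformations I*, Amer. J. Math. 106 (1984).

[We] Y. Wei, *Hausdorff dimension of nonergodic directions in higher genus via effective equidistribution*, arXiv:2611.07833.

[Wr] A. Wright, *Cylinder deformations in orbit closures of translation surfaces*, Geom. Topol. 19 (2015).

[WY] Y. Wei, P. Yang, *Hausdorff dimension of non-uniquely ergodic directions in eigenform loci*, arXiv:2607.24181.
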